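\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{as}[theor]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\bb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Homogenization of water waves over large topographies]{Convergence analysis for combined homogenization and shallow water limit of water waves over large topographies}
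\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional gravity waves in shallow water above a rapidly oscillating bottom. For bottoms of small amplitude, consistency results are due to Craig, Lannes and Sulem and to Gloria and Lee. We treat the non-perturbative case, where the waves and the bottom both have amplitude comparable to the depth. For general smooth topographies, we prove existence on the macroscopic time scale and quantitative convergence to a nonlinear homogenized system that depends on the bottom, as long as the homogenized flow is smooth and subcritical. The shallowness $\mu$ and the scale $\gamma$ of the bottom only need to satisfy $\sqrt\mu\le\gamma^{1+\kappa}$ for some $\kappa>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{General setting}

This article concerns an ideal irrotational fluid that moves under gravity between a free surface and a rapidly oscillating bottom. The question is whether long waves of large amplitude obey an effective system with non-oscillating coefficients. Three parameters are involved: the shallowness $\mu$, the amplitude of the bottom relative to the depth, and its horizontal scale $\gamma$ relative to the wavelength.

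Craig, Lannes and Sulem \cite{CLS} studied periodic bottoms of amplitude $\gamma=\sqrt\mu$. Gloria and Lee \cite{GL}, whose work is our starting point, extended their analysis to general topographies. Under a non-resonance condition, these papers show that a two-scale ansatz solves the equations up to a small remainder. Two limitations are stressed in \cite{GL}. First, without a stability estimate that is uniform in the oscillations, consistency gives neither existence nor convergence of exact solutions. Second, the regime is perturbative. The effective system is that of a flat bottom, and the separation of scales itself is attributed in \cite[Section~2.4]{GL} to the smallness of the topography.

For oscillating bottoms of amplitude one, the nonlinear effective models that we know of are formal and concern small waves \cite{RP,CGNS,KLR}. The rigorous shallow water theory \cite{ASL,Ig,La13} must be applied with the scale of the bottom as unit of length. It then yields an existence time of order $\gamma$, and energy estimates that grow like $e^{Ct/\gamma}$. The large-time results of \cite{MG,FM} exploit the smallness of the waves, and the shallow water limit of \cite{Pa} over a discontinuous bottom is linear.

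We remove both limitations in one horizontal dimension, in the range $\sqrt\mu\le\gamma^{1+\kappa}$. The waves and the bottom have amplitude one, the bottom is only assumed to be smooth and to have an averaging property, and the result concerns exact solutions. The main ingredient is a stability estimate for flows over topography that holds for arbitrarily long polynomial times, although the linearized Hamiltonian is indefinite.

\subsection{Formulation of the water wave problem}

We use the dimensionless variables of \cite{CLS,GL}. The fluid occupies the domain
\[
\{(x,z)\in\R^2:\ -1+b(x/\gamma)<z<\zeta(t,x)\}.
\]
The velocity potential $\Phi$ solves $(\mu\p_x^2+\p_z^2)\Phi=0$, has vanishing conormal derivative at the bottom, and has trace $\psi$ on the surface. The unknown is $U=(\zeta,v)$, with $v=\p_x\psi$. The discharge and the Bernoulli head are
\[
Q=\int_{-1+b(x/\gamma)}^{\zeta}\p_x\Phi\,dz,\qquad
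E=\zeta+\frac{v^2}2-\mu\frac{(v\p_x\zeta-\p_xQ)^2}{2(1+\mu(\p_x\zeta)^2)},
\]
and we set $\cZ[U]=(E,Q)$. The Dirichlet-to-Neumann operator satisfies $\frac1\mu G_\mu\psi=-\p_xQ$. Hence the Zakharov/Craig--Sulem system, with its second equation differentiated in $x$, reads
\begin{equation}\label{WW}
\p_tU+J\p_x\cZ[U]=F,\qquad U|_{t\le0}=0,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
The fluid starts from rest and is driven by a fixed source $F\in C_c^\infty((0,\infty)\times\R)^2$, which is not small. The case $F=(0,-\p_xP)$ is that of an atmospheric pressure $P$. With this formulation no preparation of initial data is needed. We return to the unforced problem in Section~\ref{sec:disc}.

A \emph{smooth solution on $[0,T]$} is a solution of \eqref{WW} in $H^\infty((-\infty,T]\times\R)$ whose depth is bounded from below by a positive constant.

\subsection{Main result}

For $\mu=0$, at a point where $b$ takes the value $\beta$, one has $E=\zeta+v^2/2$ and $Q=hv$, with $h=1+\zeta-\beta$. We invert these relations on the subcritical branch $v^2<h$. Set $b^*=\sup b$ and
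\[
\mathcal O=\big\{Z=(E,Q)\in\R^2:\ 1+E-b^*>\tfrac32|Q|^{2/3}\big\}.
\]
For $Z\in\mathcal O$ and $\beta\le b^*$, the equation $h+Q^2/(2h^2)=1+E-\beta$ has a unique root $h>|Q|^{2/3}$. We define
\begin{equation}\label{defU}
\cU(Z,\beta)=(h-1+\beta,\ Q/h),\qquad\text{so that}\qquad
\p_Z\cU=\begin{pmatrix}1&v\\v&h\end{pmatrix}^{-1},\quad v=Q/h.
\end{equation}
The map $\cU$ is smooth, and $\p_Z\cU$ is symmetric positive definite. If $b^*<1$, then $0\in\mathcal O$ and $\cU(0,\beta)=0$.

\begin{as}\label{ass}
\leavevmode
\begin{itemize}
\item The bottom satisfies $b\in C_b^\infty(\R)$ and $b^*<1$.
\item There is a probability measure $\nu$ such that $\frac1y\int_0^yf(b)\to\int f\,d\nu$ as $y\to\pm\infty$, for all continuous $f$.
\item With $\bar\cU(Z)=\int\cU(Z,\beta)\,d\nu(\beta)$, the symmetric hyperbolic system
\begin{equation}\label{hom}
\p_t\bar\cU(\bar Z)+J\p_x\bar Z=F,\qquad \bar Z|_{t\le0}=0,
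\end{equation}
has a smooth compactly supported solution $\bar Z:(-\infty,T]\times\R\to\mathcal O$.
\end{itemize}
\end{as}

Fix $L_0$ such that $\bar Z$ vanishes for $|x|\ge L_0-1$. The speed of averaging is measured by
\[
\omega(\gamma)=\gamma\sup_{\|f'\|_{L^\infty}\le1}\ \sup_{|y|\le L_0/\gamma}\Big|\int_0^y\Big(f(b)-\int f\,d\nu\Big)\Big|,
\]
which tends to $0$ with $\gamma$ by the Arzel\`a--Ascoli theorem.

\begin{theor}\label{thm:main}
Let Assumptions~\ref{ass} hold and let $\kappa>0$. There exist $\gamma_0,C>0$ such that, whenever
\[
0<\gamma\le\gamma_0\qquad\text{and}\qquad 0<\sqrt\mu\le\gamma^{1+\kappa},
\]
the water waves system \eqref{WW} has a unique smooth solution $U$ on $[0,T]$, and
\[
\big\|U-\cU\big(\bar Z,b(\tfrac\cdot\gamma)\big)\big\|_{L^\infty([0,T]\times\R)}
+\big\|\cZ[U]-\bar Z\big\|_{L^\infty([0,T]\times\R)}\le C\Big(\omega(\gamma)+\frac\mu{\gamma^2}\Big).
\]
\end{theor}

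The surface and the velocity thus carry oscillations of size one and only converge weakly, to $\bar\cU(\bar Z)$. The head and the discharge converge uniformly.

The same stability estimate applies on the other side of the diagonal $\gamma=\sqrt\mu$, where the limit is different.

\begin{theor}\label{thm:rough}
Let $b$ be smooth and $1$-periodic, with $b^*<1$, and let $\kappa>0$. Let $Z^*$ be a solution as in Assumptions~\ref{ass} for the constant bottom $b^*$. If $\mu$ is small enough and $\gamma\le\mu^{1/2+\kappa}$, then \eqref{WW} has a unique smooth solution on $[0,T]$, and
\[
\|U-\cU(Z^*,b^*)\|_{L^\infty([0,T]\times\R)}\le C\big(\gamma/\sqrt\mu+\mu\big).
\]
\end{theor}

For periodic bottoms and $\gamma=\mu^\theta$, the limit is therefore identified for every $\theta>0$ except $\theta=\frac12$. It is given by \eqref{hom} if $\theta<\frac12$, and by the Saint-Venant system over the flat line of crests if $\theta>\frac12$. In particular, the exponent $1$ in the condition $\sqrt\mu\le\gamma^{1+\kappa}$ cannot be lowered.

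\subsection{Discussion of the assumptions and examples}\label{sec:disc}

No condition is imposed on the spectrum of $b$. The role of the non-resonance condition is played by $\bar Z\in\mathcal O$, which says that the Froude number stays below one above the highest crests. The third item of Assumptions~\ref{ass} holds until the homogenized flow forms a singularity or becomes critical.

The averaging property holds for periodic bottoms, with $\omega(\gamma)\lesssim\gamma$, and for almost periodic ones. It holds almost surely for stationary ergodic bottoms with realizations in $C_b^\infty$. If in addition $b$ is uniformly bounded and has finite range of dependence, then $\mathbb E\,\omega(\gamma)\lesssim\sqrt\gamma$. To see this, write $f(b)$ as an integral of the functions $f'(\lambda)\one_{b>\lambda}$, and apply Doob's inequality to the sums over even and odd blocks.

The homogenized system retains the whole distribution of the bottom. Indeed, its characteristic speeds at the state $(E,0)$ are $\pm(\int(1+E-\beta)^{-1}d\nu(\beta))^{-1/2}$, and this Stieltjes transform determines $\nu$. In particular, \eqref{hom} is a flat-bottom Saint-Venant system only if $\nu$ is a Dirac mass.

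The forced formulation contains the unforced one. Let $\bar Z$ be a smooth, compactly supported, $\mathcal O$-valued solution of the unforced homogenized system on $[1,T]$. Extend it smoothly to earlier times within $\mathcal O$, by switching off first $Q$ and then $E$, and define $F$ by \eqref{hom}. Theorem~\ref{thm:main} then provides exact \emph{unforced} water waves on $[1,T]$ whose head and discharge converge to $\bar Z$.

Two restrictions remain. We do not treat the diagonal $\gamma=\sqrt\mu$, so our theorems do not contain the small-bottom regime of \cite{CLS,GL}. Steady streams over ripples at the scale of the depth are subject to resonant instabilities \cite{Yih,RG}, and we do not expect our stability estimate to hold there for large bottoms. We also do not treat two horizontal dimensions, where our control of the stretching of the surface (Lemma~\ref{lem:rho}) has no evident analogue.

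\subsection{Outline of article}

Section~\ref{sec:formal} explains the homogenized system and the stability mechanism. Section~\ref{sec:DN} describes the Dirichlet-to-Neumann map, and Section~\ref{sec:app} constructs approximate solutions of arbitrary order. Section~\ref{sec:lin} contains the linear stability estimate. The main results are proved in Section~\ref{sec:proof}.

\subsection*{Notation}
\begin{itemize}
\item We set $\e=\sqrt\mu$. In Sections~\ref{sec:DN}, \ref{sec:lin} and~\ref{sec:proof} we use \emph{depth units}: the variables $(t,x)/\e$ are renamed $(t,x)$. System \eqref{WW} keeps its form, with $\mu=1$, with source $F_\e=\e F(\e\,\cdot)$, and with bottom $z=\bb(x):=-1+b(\e x/\gamma)$. We write it as $\cP(U)=F_\e$ on $\Sigma=(-\infty,T/\e]\times\R$.
\item A second small parameter $\delta$ satisfies, for some fixed $p\ge1$,
\begin{equation}\label{param}
\delta^p\le\e\le\delta.
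\end{equation}
For Theorem~\ref{thm:main} we take $\delta=\sqrt\mu/\gamma\le\gamma^\kappa$ and $p=1+1/\kappa$. For Theorem~\ref{thm:rough} we take $\delta=\e$. The constants $c,C>0$, and those in $\lesssim$ and $O(\cdot)$, do not depend on the small parameters. They may depend on the number of derivatives.
\item $|\cdot|_s$ is the norm of $H^s(\Sigma)$, and $H^s_+$ is the subspace of real functions that vanish for $t\le0$. The norms $\|\cdot\|_{C^k}$ are taken on $\Sigma$. The norms $\|\cdot\|_{H^s}$ and the $L^2$ product $(\cdot,\cdot)$ are taken on $\R$ at fixed time. We set $D=-i\p_x$.
\item A family of functions $q$ on $\Sigma$ is \emph{slow} if $|\p_t^j\p_x^lq|\lesssim\e^j\delta^l$ for all $j,l\ge0$.
\item $\Op^r$ is the class of families of pseudo-differential operators $\Op(q)$ such that $|\p_t^j\p_x^l\p_\xi^kq|\lesssim\e^j\delta^l\langle\xi\rangle^{r-k}$. An operator is \emph{negligible} if it is $O(\delta^k)$ from $H^{-s}$ to $H^s$ for all $k,s$.
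\end{itemize}

\section{Formal asymptotic analysis}\label{sec:formal}

This section is heuristic and is not used in the proofs.

\subsection{The homogenized system}

If the solution does not oscillate in time, then \eqref{WW} shows that $\p_x\cZ[U]$ is bounded. Hence $E$ and $Q$ do not oscillate in space. Dispersive terms have relative size $\mu/\gamma^2$, so that $U\approx\cU(\cZ[U],b(\cdot/\gamma))$. Averaging \eqref{WW} gives \eqref{hom}. For $\mu=0$ this is an instance of large oscillations carried by a linearly degenerate field, as in \cite{E,CG}.

\subsection{The stability mechanism}

In depth units, the linearized system has the form $\p_tu+J\p_x\cH u=0$, where $\cH$ has principal symbol
\[
\begin{pmatrix}a&V\\V&\tanh(m\xi)/\xi\end{pmatrix},\qquad (a,V,m)\approx(1,v,h).
\]
The coefficients vary at rate $\delta$ in space and at rate $\e\ll\delta$ in time, and we must reach times of order $1/\e$. The usual energy grows at rate $\delta$, which is too fast. The Hamiltonian $(\cH u,u)$ varies at rate $\e$, but it is indefinite at high frequencies as soon as $V\neq0$. The wave action \cite{BG} is positive on each branch of the dispersion relation. However, its conservation requires the two branches to decouple, which fails near $\xi=0$.

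We use the Hamiltonian at low frequencies and the wave action elsewhere. A Fourier cut-off between the two regions would create an error of size $\delta$. We cut instead with a function of a modified generator, which commutes with the evolution up to $O(\e)$. Subcriticality ensures that this cut-off lives where the Hamiltonian is positive.

Higher Sobolev norms could still grow exponentially, through the stretching of the surface by the flow. In one dimension the conservation of mass prevents this. These norms then grow only polynomially in $1/\e$, which an accurate approximate solution can compensate.

\section{The Dirichlet-to-Neumann map}\label{sec:DN}

\subsection{Conformal representation}

To treat both theorems at once, we consider $\bb,\bb^+\in C_b^\infty(\R)$ and $\zeta\in C_b^\infty(\Sigma)$ such that
\begin{equation}\label{geom}
\bb\le\bb^+\le\zeta-c,\qquad \|\bb\|_{L^\infty}+\|\zeta\|_{C^3}\lesssim1,\qquad \|\bb^+\|_{C^k}\lesssim1\quad\text{for all }k.
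\end{equation}
No uniform bound on the derivatives of $\bb$ is assumed.

At fixed time, let $\mathcal A+i\Theta$ map the fluid domain conformally onto $\R\times(0,1)$, preserving the two ends. Then $\Theta$ is the bounded harmonic function equal to $0$ on the bottom and to $1$ on the surface. Set $\alpha(x)=\mathcal A(x,\zeta(x))$, and define the conformal depth $m$ by
\begin{equation}\label{defm}
1/m=\p_x\alpha=(1+(\p_x\zeta)^2)\,\p_z\Theta|_{z=\zeta}.
\end{equation}
The discharge is the trace on the surface of the stream function that vanishes on the bottom, so it is conformally invariant. In the flat strip it is obtained by applying the multiplier $\tanh(\xi)/\xi$ to the tangential derivative of the potential. This gives the classical formula
\begin{equation}\label{defK}
Q=Kv:=\frac{\tanh(mD)}{mD}(mv)=\int_\R k_0\big(\alpha(\cdot)-\alpha(x')\big)v(x')\,dx'.
\end{equation}
Here $mD=-i\p_\alpha$ is self-adjoint on $L^2(dx/m)$, and $k_0(\tau)=\frac1\pi\log\coth\frac{\pi|\tau|}4$ has Fourier transform $\tanh(\xi)/\xi$. The operator $K$ is symmetric on $L^2(dx)$, and it depends on the domain only through $m$.

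\begin{lem}\label{lem:K}
Let $m\in C_b^\infty(\Sigma)$, with $c\le m\le C$.
\begin{itemize}
\item[(i)] We have $K=\tanh(D)/D+K_1$, with $K_1w=\int k_1(t,x,\tau)w(x-\tau)\,d\tau$. The derivatives of order $j$ of $k_1$ are $O(\|m\|_{C^j}e^{-c|\tau|})$, and $k_1$ is locally Lipschitz in $m$ for these norms. In particular, $|Kw|_s\lesssim|w|_s+\|m\|_{C^s}|w|_0$.
\item[(ii)] If $m$ is slow, then $K-\Op(\tanh(m\xi)/\xi)\in\delta\Op^{-r}$ for all $r$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\alpha(x)-\alpha(x-\tau)=\tau\bar\alpha$, with $\bar\alpha=\int_0^1m(t,x-\lambda\tau)^{-1}d\lambda$. The function $\varphi(\tau)=\tau k_0'(\tau)=-\tau/(2\sinh\frac{\pi\tau}2)$ is smooth, and it decays exponentially together with its derivatives. For $\lambda_0>0$,
\[
k_0(\tau\bar\alpha)-k_0(\tau\lambda_0)=\int_{\lambda_0}^{\bar\alpha}\varphi(\lambda\tau)\frac{d\lambda}\lambda.
\]
The choice $\lambda_0=1$, the chain rule and interpolation give (i). For (ii), take $\lambda_0=1/m(t,x)$, so that $k_0(\tau\lambda_0)$ has Fourier transform $\tanh(m\xi)/\xi$. Since $\p_t^j\p_x^l\p_\tau^k(\bar\alpha-\lambda_0)=O(\e^j\delta^{l+1}\langle\tau\rangle)$, the derivative $\p_t^j\p_x^l$ of the right-hand side is $O(\e^j\delta^{l+1})$ in the Schwartz class in $\tau$.
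\end{proof}

\begin{lem}\label{lem:m}
Under \eqref{geom}, $\|1/m\|_{C^k}\lesssim1+\|\zeta\|_{C^{k+3}}$. Moreover, $\zeta\mapsto1/m$ is uniformly Lipschitz from bounded sets of $C^{k+3}$ to $C^k$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,c/2]$ and $\chi(c)=1$. The change of variables $z=\bb^++\tilde z+\chi(\tilde z)(\zeta-\bb^+-c)$ maps the fixed domain $\{\bb-\bb^+<\tilde z<c\}$ onto the fluid domain. The Laplacian becomes a uniformly elliptic operator $\tilde\Delta$ without zeroth-order term. Its coefficients involve two derivatives of $\zeta$, and they do not depend on $\zeta$ for $\tilde z\le c/2$.

Let $\tilde\Theta$ be the transform of $\Theta$. Let $N_k$ be the supremum, over $t$ and $j+l\le k$, of the $C^{2,1/2}$ norms of $\p_t^j\p_x^l\tilde\Theta$ in the layer $\{c/4<\tilde z<c\}$. For $j\ge1$, the function $\p_t^j\tilde\Theta$ has zero boundary values and solves $\tilde\Delta\p_t^j\tilde\Theta=-[\p_t^j,\tilde\Delta]\tilde\Theta$. The source is supported in $\{\tilde z\ge c/2\}$. Since the domain has bounded height, the maximum principle bounds $\|\p_t^j\tilde\Theta\|_{L^\infty}$ by the supremum of the source. Interior estimates in $\{0<\tilde z<c/2\}$ then control all its $x$-derivatives on the line $\tilde z=c/4$. For $j=0$ we use $0\le\tilde\Theta\le1$ instead. Schauder's estimate for $\p_t^j\p_x^l\tilde\Theta$ in the layer now gives
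\[
N_k\lesssim1+\sum_{i=1}^k(1+\|\zeta\|_{C^{i+3}})N_{k-i}.
\]
By induction and interpolation, $N_k\lesssim1+\|\zeta\|_{C^{k+3}}$, and we conclude by \eqref{defm}. The Lipschitz bound follows from the same argument applied to $\tilde\Delta_1(\tilde\Theta_1-\tilde\Theta_2)=(\tilde\Delta_2-\tilde\Delta_1)\tilde\Theta_2$.
\end{proof}

\subsection{Linearization}

To any state $U=(\zeta,v)$, not necessarily a solution, we associate
\begin{equation}\label{BVa}
B=\frac{v\p_x\zeta-\p_xQ}{1+(\p_x\zeta)^2},\qquad V=v-B\p_x\zeta,\qquad a=1+\p_tB+V\p_xB.
\end{equation}
Thus $(V,B)$ is the velocity at the surface. For a variation $(\eta,\dot v)$ of $U$, the good unknown is
\[
\mathsf T(\eta,\dot v)=(\eta,w),\qquad w=\dot v-\p_x(B\eta).
\]
The variation of $\Phi$ is harmonic, satisfies the Neumann condition at the bottom, and has trace $\dot\psi-B\eta$. Hence $\dot Q=Kw+V\eta$, which is the shape derivative formula of Lannes \cite{La05,La13}. Differentiating the definition of $E$ gives $\dot E=\eta+Vw+V(\p_xB)\eta+B\p_x\dot Q$. Substituting these two identities, we find
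\begin{equation}\label{lin}
\cP'(U)=\mathsf T^{-1}(\p_t+L)\mathsf T,\qquad L=J\p_x\cH,\qquad\cH=\begin{pmatrix}a&V\\V&K\end{pmatrix}.
\end{equation}

\subsection{Asymptotic expansion}

In this subsection $\bb=\bb^+=-1+b(\delta x)$, $h=\zeta-\bb$ and $\p_y=\delta^{-1}\p_x$. A \emph{local expression} is a polynomial in $1/h$ and in the functions $\p_y^l(\zeta,v,\bb)$, $l\ge0$. We need the usual shallow water expansion \cite[Section~3.6]{La13} in the following form.

\begin{prop}\label{prop:exp}
There are local expressions $\cZ_k(U)$, with $\cZ_k(0)=0$ and $\cZ_0(U)=(\zeta+v^2/2,hv)$, such that the following holds. If $U$ is slow and supported in a box of side $O(1/\e)$, and if $h\ge c$, then for all $N,s$,
\[
\Big|\cZ[U]-\sum_{k<N}\delta^{2k}\cZ_k(U)\Big|_s\lesssim\e^{-1}\delta^{2N}.
\]
Moreover, $a,V,m$ are slow, and $(a,V,m)=(1,v,h)+O(\delta^2)$.
\end{prop}

\begin{proof}
Let $\Theta_0=(z-\bb)/h$. Let $\Theta_{k+1}$ solve $\p_z^2\Theta_{k+1}=-\p_y^2\Theta_k$ and vanish at $z=\bb$ and $z=\zeta$. These are polynomials in $z$ whose coefficients are local expressions. The sum $\sum_{k<N}\delta^{2k}\Theta_k$ has the same boundary values as $\Theta$, and its Laplacian is $\delta^{2N}\p_y^2\Theta_{N-1}$. By the maximum principle and Schauder's estimate, it differs from $\Theta$ by $O(\delta^{2N})$, together with its gradient. By \eqref{defm},
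\[
m=h+\sum_{1\le k<N}\delta^{2k}m_k+r_N,\qquad\|r_N\|_{C^0}\lesssim\delta^{2N},
\]
with local expressions $m_k$. By Lemma~\ref{lem:m}, $r_N$ is bounded in every $C^s$. Interpolation gives $\|r_{2N}\|_{C^s}\lesssim\delta^{2N}$, and therefore $\|r_N\|_{C^s}\lesssim\delta^{2N}$. Since $N$ is arbitrary, \eqref{param} shows that $m$ is slow.

Next, $\tanh(\xi)/\xi=\sum_{k<N}c_k\xi^{2k}+O(\xi^{2N})$ on $\R$, with $c_0=1$. By \eqref{defK} and the spectral theorem,
\[
\Big|Q-\sum_{k<N}c_k(mD)^{2k}(mv)\Big|_0\lesssim|(mD)^{2N}(mv)|_0\lesssim\e^{-1}\delta^{2N}.
\]
By Lemma~\ref{lem:K}, this remainder is $O(\e^{-1})$ in every $H^s(\Sigma)$. The same interpolation argument extends the bound to all norms $|\cdot|_s$, and shows that $Q$ is slow. It remains to insert the expansion of $m$, and to use \eqref{BVa} and the definition of $E$.
\end{proof}

\section{Construction of the two-scale expansion}\label{sec:app}

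In this section $(t,x)$ are the macroscopic variables, and $b_\gamma=b(\cdot/\gamma)$. Let $\cB$ be the class of families of smooth functions on $(-\infty,T]\times\R$ that are supported in a fixed compact subset of $\{t\ge0\}$, and whose derivatives $\p_t^j(\gamma\p_x)^l$ are all uniformly bounded. In depth units, with $\delta=\e/\gamma$, they are slow and supported in a box of side $O(1/\e)$.

\begin{prop}\label{prop:SV}
Under Assumptions~\ref{ass}, for small $\gamma$, the Saint-Venant system
\begin{equation}\label{SV}
\p_t\cU(Z_0,b_\gamma)+J\p_xZ_0=F
\end{equation}
has a solution $Z_0\in\cB$, and $\|Z_0-\bar Z\|_{L^\infty}\lesssim\omega(\gamma)$.
\end{prop}

\begin{prop}\label{prop:app}
Let $Z_0\in\cB$ solve \eqref{SV}, with values in a fixed compact subset of $\mathcal O$. Assume that $\delta=\e/\gamma$ is small and satisfies \eqref{param}. For every $N$ there is $U_a\in\cU(Z_0,b_\gamma)+\delta^2\cB$ such that $\cZ[U_a]=Z_0+O(\delta^2)$ in $L^\infty$ and, in depth units,
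\[
|\cP(U_a)-F_\e|_s\lesssim\e^{-1}\delta^{2N}\qquad\text{for all }s.
\]
\end{prop}

Both proofs rely on energy estimates for time derivatives only, as in \cite{BM}, since these derivatives do not fall on the bottom.

\subsection{Proof of Proposition~\ref{prop:SV}}

\step1 The corrector. Let $f(t,x,\beta)=\cU(\bar Z,\beta)-\bar\cU(\bar Z)$. This function vanishes for $|x|\ge L_0-1$ and has mean zero with respect to $\nu$. Set
\[
\mathcal C(t,x)=\int_{-L_0}^xf(t,x',b_\gamma(x'))\,dx'
=\int_{-L_0}^x\int_{x''}^x(\p_xf)(t,x'',b_\gamma(x'))\,dx'\,dx''.
\]
The second expression shows that $\p_t^j\mathcal C=O(\omega)$ for $|x|\le L_0$ and all $j$. Take $\chi\in C_c^\infty(-L_0,L_0)$ equal to $1$ for $|x|\le L_0-1$, and set $\tilde Z=\bar Z-\chi J\p_t\mathcal C$. By \eqref{hom},
\[
g:=F-\p_t\cU(\tilde Z,b_\gamma)-J\p_x\tilde Z=\p_t\big(\cU(\bar Z,b_\gamma)-\cU(\tilde Z,b_\gamma)\big)+\chi'\p_t\mathcal C.
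\]
Thus $g$ is supported in $|x|\le L_0$, and $\p_t^jg=O(\omega)$ for all $j$.

\step2 Uniform estimates. For fixed $\gamma$, \eqref{SV} is symmetric hyperbolic. Its solution vanishing for $t\le0$ remains smooth as long as it stays in a compact subset of $\mathcal O$ with bounded first derivatives, and it propagates at bounded speed. The difference $Y=Z_0-\tilde Z$ solves
\begin{equation}\label{eqY}
\p_t\big(\cU(\tilde Z+Y,b_\gamma)-\cU(\tilde Z,b_\gamma)\big)+J\p_xY=g.
\end{equation}
Assume as a bootstrap hypothesis that $|\p_t^iY|\le c$ for $i\le2$, with $c$ small. Then $S=\p_Z\cU(Z_0,b_\gamma)$ is uniformly positive, and $S$ and $\p_tS$ are bounded. For $j\le3$, differentiating \eqref{eqY} gives
\begin{equation}\label{eqYj}
|(S\p_t+J\p_x)\p_t^jY|\lesssim|\p_t^jg|+\sum_{i\le j}|\p_t^iY|,
\end{equation}
because each product contains at most one derivative of $Y$ of order $3$ or more. The energy estimate yields $\|\p_t^jY\|_{L^2}\lesssim\omega$ for $j\le3$. By \eqref{eqYj} again, $\|\p_t^jY\|_{H^1}\lesssim\omega$ for $j\le2$. For small $\gamma$ this closes the bootstrap, and $\p_xZ_0$ is bounded by \eqref{SV}. Hence $Z_0$ exists up to time $T$, and $Z_0-\bar Z=O(\omega)$.

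For $j\ge4$, each product contains at most one derivative of $Y$ of order $j-1$ or more. So \eqref{eqYj} only requires $L^\infty$ bounds up to order $j-2$. By induction, all time derivatives of $Z_0$ are bounded in $H^1$. The bounds on $\p_t^j(\gamma\p_x)^lZ_0$ follow from \eqref{SV}, by induction on $l$. \qed

\subsection{Proof of Proposition~\ref{prop:app}}

Set $U_0=\cU(Z_0,b_\gamma)\in\cB$ and $S=\p_Z\cU(Z_0,b_\gamma)$. We look for $U_a=\sum_{k<N}\delta^{2k}U_k$, with $U_k\in\cB$. By \eqref{defU} and Taylor's formula,
\[
\sum_{k<N}\delta^{2k}\cZ_k(U_a)\in Z_0+\sum_{1\le k<N}\delta^{2k}(S^{-1}U_k+q_k)+\delta^{2N}\cB,
\]
where $q_k\in\cB$ depends only on $U_0,\dots,U_{k-1}$. Define recursively $Z_k$ and $U_k$ by
\[
\p_t(SZ_k)+J\p_xZ_k=\p_t(Sq_k),\qquad Z_k|_{t\le0}=0,\qquad U_k=S(Z_k-q_k).
\]
All time derivatives of $S$ are bounded, and the source belongs to $\cB$. The estimates of Step~2 above, which are now linear, show that $Z_k$ and $U_k$ belong to $\cB$. By construction,
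\[
\p_tU_a+J\p_x\sum_{k<N}\delta^{2k}Z_k=F,
\]
and the claims follow from Proposition~\ref{prop:exp}. \qed

\section{Linear stability}\label{sec:lin}

\subsection{Statement of the estimates}

In this section, $a,V,m\in C_b^\infty(\Sigma)$ are arbitrary real functions, and $K$ and $L$ are given by \eqref{defK} and \eqref{lin}. For an integer $n\ge5$ we assume that
\begin{equation}\label{H1}
|\p_t^j\p_x^l(a,V,m)|\lesssim\e^j\delta^l\quad\text{for }j+l\le n,\qquad\min(a,\,m,\,am-V^2)\ge c.
\end{equation}
Set $X^s=H^{s-1/4}\times H^{s-3/4}$, $X=X^0$, and $\lambda_k=1+\|(a,V,m)\|_{C^k}$.

\begin{theor}\label{thm:energy}
There is $n=n(p)$ such that, under \eqref{param} and \eqref{H1} and for small $\delta$, the following holds. For every $g\in H^\infty_+$, the equation $(\p_t+L)u=g$ has a unique solution $u\in H^\infty_+$, and
\[
\|u(t)\|_X\le C\int_0^te^{C\e(t-t')}\|g(t')\|_X\,dt'.
\]
\end{theor}

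\begin{prop}\label{prop:tame}
Assume in addition that there is a slow function $\varrho\ge c$ with
\begin{equation}\label{H2}
\|\p_t\varrho+\p_x(\varrho V)\|_{C^1}\lesssim\e.
\end{equation}
Then $|u|_s\lesssim\e^{-2s-3}\big(|g|_{s+1}+\lambda_{s+5}|g|_1\big)$ for all integers $s\ge0$.
\end{prop}

In the variable $\delta x$, the classes $\Op^r$ are the semiclassical classes with parameter $\delta$. We use the following standard facts \cite{Zw}.
\begin{itemize}
\item Elements of $\Op^r$ are uniformly bounded from $H^s$ to $H^{s-r}$. Their time derivatives belong to $\e\Op^r$.
\item Products and adjoints are given by the products and adjoints of the symbols, up to $\delta$ times an operator of one order less. The product of two operators whose symbols have separated $\xi$-supports is negligible.
\item If a symmetric element of $\Op^r$ has principal symbol at least $c\langle\xi\rangle^r$, then for small $\delta$ it is uniformly coercive on $H^{r/2}$, and uniformly invertible from $H^s$ to $H^{s-r}$.
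\end{itemize}

\subsection{Proof of Theorem~\ref{thm:energy}}

Write $u=(\eta,w)$. By Lemma~\ref{lem:K}(i), in the unknowns $(\sqrt a\,\eta,\langle D\rangle^{-1/2}w)$ the generator is a first-order pseudo-differential operator that is skew-symmetric up to order zero. For fixed parameters the system is therefore symmetric hyperbolic, which gives existence and uniqueness.

It remains to construct a quadratic form $\cE(t,u)\simeq\|u\|_X^2$ such that
\begin{equation}\label{goal}
\frac{d}{dt}\cE\lesssim\mathcal N\|u\|_X,\qquad\mathcal N:=\|g\|_X+\e\|u\|_X.
\end{equation}
We argue as if $a,V,m$ were slow. Each bound below involves finitely many symbol seminorms, and by \eqref{param} each expansion can be stopped at an order that depends only on $p$. This determines $n(p)$.

\step1 A positive Hamiltonian. By \eqref{H1}, there is $\xi_1>0$ such that $a\tanh(m\xi)/\xi-V^2\ge c/2$ for $|\xi|\le4\xi_1$. Let $\Gamma\ge0$ be smooth and even, equal to $0$ for $|\xi|\le3\xi_1$ and to a large constant for $|\xi|\ge4\xi_1$. Set
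\[
\cH_\flat=\cH+\begin{pmatrix}0&0\\0&\Gamma(D)\end{pmatrix},\qquad\Lambda=JD\cH_\flat.
\]
By Lemma~\ref{lem:K}(ii), $\cH_\flat\in\Op^0$ is symmetric, with uniformly positive principal symbol. Hence $\|u\|_\flat^2=(\cH_\flat u,u)$ defines a norm uniformly equivalent to that of $L^2$. For this norm $\Lambda$ is self-adjoint, with domain $H^1$. The difference $L-i\Lambda$ is a Fourier multiplier of order one, supported in $|\xi|\ge3\xi_1$.

Since $[D,\cH_\flat]\in\delta\Op^0$,
\[
c\|Du\|_{L^2}-C\delta\|u\|_{L^2}\le\|\Lambda u\|_\flat\le C\|Du\|_{L^2}+C\delta\|u\|_{L^2}.
\]
We can thus fix $\tau>0$, and then $\xi_0>0$, such that for small $\delta$,
\begin{equation}\label{gap}
\begin{aligned}
\|\Lambda u\|_\flat&\ge4\tau\|u\|_\flat&&\text{if }\operatorname{supp}\hat u\subset\{|\xi|\ge\xi_1\},\\
\|\Lambda u\|_\flat&\le\tfrac\tau2\|u\|_\flat&&\text{if }\operatorname{supp}\hat u\subset\{|\xi|\le4\xi_0\}.
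\end{aligned}
\end{equation}
Let $\chi\in C_c^\infty(-2\tau,2\tau)$ be real, even, and equal to $1$ on $[-\tau,\tau]$. Define
\[
\Pi=\chi(\Lambda).
\]
This operator preserves real functions, because $i\Lambda$ does and $\chi$ is even. Its $L^2$ adjoint is $\Pi^*=\cH_\flat\Pi\cH_\flat^{-1}$. By ellipticity and duality, $(\Lambda\pm i)^{-s}$ is uniformly bounded from $L^2$ to $H^s$ and from $H^{-s}$ to $L^2$, for all integers $s\ge0$. Hence $\Pi$ is uniformly bounded from $H^{-s}$ to $H^s$.

\step2 Frequency localization. We claim that
\begin{equation}\label{loc}
\one_{|D|\ge2\xi_1}\Pi,\qquad\Pi\one_{|D|\ge3\xi_1},\qquad\one_{|D|\le3\xi_0}(1-\Pi)\qquad\text{are negligible.}
\end{equation}
In this step, operator norms are those induced by $\|\cdot\|_\flat$.

Let $\mathsf E=\one_{[-2\tau,2\tau]}(\Lambda)$ and $\xi_1\le r'<r''\le2\xi_1$. Let $\theta=\theta(D)$ be a smooth cut-off, equal to $0$ for $|\xi|\le(r'+r'')/2$ and to $1$ for $|\xi|\ge r''$. From $\Lambda\theta\mathsf E=\theta\mathsf E\,\Lambda\mathsf E+[\Lambda,\theta]\mathsf E$ and \eqref{gap}, we get
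\[
4\tau\|\theta\mathsf E\|\le2\tau\|\theta\mathsf E\|+\|[\Lambda,\theta]\mathsf E\|.
\]
Now $[\Lambda,\theta]\in\delta\Op^0$, and $[\Lambda,\theta]\one_{|D|<r'}$ is negligible. So for every $k$,
\[
\|\one_{|D|\ge r''}\mathsf E\|\lesssim\delta\|\one_{|D|\ge r'}\mathsf E\|+\delta^k.
\]
Iterating over $k$ subintervals of $[\xi_1,2\xi_1]$ gives $\|\one_{|D|\ge2\xi_1}\mathsf E\|\lesssim\delta^k$.

Next let $\mathsf E'=\one_{\R\setminus(-\tau,\tau)}(\Lambda)$ and $3\xi_0\le r''<r'\le4\xi_0$. Let $\theta$ now be equal to $1$ for $|\xi|\le r''$ and to $0$ for $|\xi|\ge(r'+r'')/2$. From $\theta\mathsf E'=(\Lambda\theta\mathsf E'-[\Lambda,\theta]\mathsf E')\Lambda^{-1}\mathsf E'$ and \eqref{gap}, we get
\[
\|\theta\mathsf E'\|\le\tfrac12\|\theta\mathsf E'\|+\tau^{-1}\|[\Lambda,\theta]\mathsf E'\|.
\]
The same iteration gives $\|\one_{|D|\le3\xi_0}\mathsf E'\|\lesssim\delta^k$.

Since $\Pi=\mathsf E\Pi$ and $1-\Pi=\mathsf E'(1-\Pi)$, the first and third operators in \eqref{loc} are $O(\delta^k)$ on $L^2$ for all $k$. They are also bounded from $H^{-s}$ to $H^s$ for all $s$, so they are negligible by interpolation. The adjoint of the second one is $\one_{|D|\ge3\xi_1}\cH_\flat\Pi\cH_\flat^{-1}$. It is negligible because $\one_{|D|\ge3\xi_1}\cH_\flat\one_{|D|<2\xi_1}$ and $\one_{|D|\ge2\xi_1}\Pi$ are.

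\step3 Low frequencies. Let $\tilde\chi$ be a compactly supported almost analytic extension of $\chi$. Differentiating the Helffer--Sj\"ostrand formula \cite{Zw} gives
\[
\p_t\Pi=-\frac1\pi\int_{\mathbb C}\bar\p\tilde\chi(\lambda)\,(\Lambda-\lambda)^{-1}(\p_t\Lambda)(\Lambda-\lambda)^{-1}\,d^2\lambda.
\]
On the support of $\tilde\chi$ the resolvent is $O(|\operatorname{Im}\lambda|^{-1})$ from $H^{-1}$ to $L^2$, and $\p_t\Lambda$ is $O(\e)$ from $L^2$ to $H^{-1}$. Thus $\p_t\Pi$ is $O(\e)$ from $H^{-1}$ to $L^2$. Moreover, $\Pi$ commutes with $\Lambda$, and both $(L-i\Lambda)\Pi$ and $\Pi(L-i\Lambda)$ are negligible by \eqref{loc}. For $u_\flat=\Pi u$ and $u_\sharp=(1-\Pi)u$ we deduce
\begin{equation}\label{split}
\|(\p_t+i\Lambda)u_\flat\|_{L^2}+\|(\p_t+L)u_\sharp\|_X\lesssim\mathcal N.
\end{equation}
Since $\Lambda$ is self-adjoint and $\p_t\cH_\flat=O(\e)$, the form $\cE_\flat=\|u_\flat\|_\flat^2$ satisfies \eqref{goal}.

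\step4 A Riccati equation. Let $P=P(D)$ be a smooth even cut-off with values in $[0,1]$, equal to $0$ for $|\xi|\le\xi_0$ and to $1$ for $|\xi|\ge2\xi_0$. The symmetric operator $G_\sharp=DKD+1-P$ has principal symbol
\[
g_\sharp=\xi\tanh(m\xi)+1-P(\xi)\ge c\langle\xi\rangle.
\]
Set $r_0=i\sqrt{g_\sharp/a}$. In this step and the next, juxtaposition denotes composition of operators. We construct $R\in\Op(r_0)+\delta\Op^0$ such that
\begin{equation}\label{ric}
\cR:=RaR+G_\sharp+RV\p_x-\p_xVR\in\e\Op^{1/2}.
\end{equation}
This is a decoupling procedure in the spirit of \cite{Ta}. For $R=\Op(r_0)$ the principal symbols cancel, and $\cR\in\delta\Op^{1/2}$. Suppose that $\cR=\Op(q)\in\delta^k\Op^{1/2}$, with $k\ge1$. Add to $R$ the operator $R'=\Op(-q/(2ar_0))\in\delta^k\Op^0$. The new error is
\[
(\cR+R'aR+RaR')+R'aR'+(R'V\p_x-\p_xVR'),
\]
and each of these three terms belongs to $\delta^{k+1}\Op^{1/2}$. By \eqref{param}, finitely many corrections give \eqref{ric}.

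Set $\mathsf M=Ra-\p_xV$ and $I=(R-R^*)/(2i)$. Expanding the products, with $\mathsf M^*=aR^*+V\p_x$ and $G_\sharp^*=G_\sharp$, we obtain the identity
\begin{equation}\label{action}
2i(\mathsf MI+I\mathsf M^*)=\cR-\cR^*.
\end{equation}
The operator $I$ is symmetric, with principal symbol $\sqrt{g_\sharp/a}$. It is therefore a uniformly coercive isomorphism from $H^{1/4}$ to $H^{-1/4}$.

\step5 High frequencies. Define
\[
\mathsf N(\eta,w)=(\eta,\p_x^{-1}Pw),\qquad L_\sharp(\eta,\phi)=\big(\p_x(V\eta)-G_\sharp\phi,\ V\p_x\phi+a\eta\big).
\]
A direct computation gives
\[
(\mathsf NL-L_\sharp\mathsf N)\begin{pmatrix}\eta\\w\end{pmatrix}
=\begin{pmatrix}\p_xK(1-P)w+(1-P)\p_x^{-1}Pw\\V(1-P)w-(1-P)(a\eta+Vw)\end{pmatrix}.
\]
This operator is uniformly bounded from $H^{-s}$ to $H^s$, and it is negligible on frequencies $|\xi|>3\xi_0$. By \eqref{loc}, its composition with $1-\Pi$ is negligible. So by \eqref{split}, the real pair $(\eta_\sharp,\phi)=\mathsf Nu_\sharp$ satisfies
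\[
\|(\p_t+L_\sharp)(\eta_\sharp,\phi)\|_{H^{-1/4}\times H^{1/4}}\lesssim\mathcal N.
\]
Set $\mathsf z=\eta_\sharp-R\phi$. In $H^{-1/4}$ we have
\[
\p_t\mathsf z=\mathsf M\mathsf z+\cR\phi-(\p_tR)\phi+O(\mathcal N)=\mathsf M\mathsf z+O(\mathcal N).
\]
The wave action is $\cE_\sharp=(I^{-1}\mathsf z,\mathsf z)$. With $f=I^{-1}\mathsf z$, which satisfies $\|f\|_{H^{1/4}}\lesssim\|u\|_X$,
\[
\frac d{dt}\cE_\sharp=\big((\mathsf MI+I\mathsf M^*-\p_tI)f,f\big)+O(\mathcal N\|u\|_X).
\]
By \eqref{ric} and \eqref{action}, $\cE_\sharp$ satisfies \eqref{goal}.

It remains to check coercivity. The symbol $\sqrt{g_\sharp/a}$ is real and even in $\xi$, so $\Op(r_0)\phi$ is purely imaginary, whereas $\eta_\sharp$ is real. By ellipticity, for small $\delta$,
\[
\cE_\sharp\simeq\|\mathsf z\|_{H^{-1/4}}^2\simeq\|\eta_\sharp\|_{H^{-1/4}}^2+\|\phi\|_{H^{1/4}}^2\simeq\|(\eta_\sharp,Pw_\sharp)\|_X^2.
\]
By \eqref{loc}, $\|(1-P)w_\sharp\|_{L^2}\lesssim\e\|u\|_X$. Hence $\cE=\cE_\flat+\cE_\sharp\simeq\|u\|_X^2$, and Gronwall's lemma concludes the proof. \qed

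\subsection{Proof of Proposition~\ref{prop:tame}}

\step1 Space derivatives. Let $\cD=\varrho^{-1}\p_x$ and $s\ge1$. Then $\|u\|_{X^s}\simeq\|\cD^su\|_X+\|u\|_X$. We claim that
\begin{equation}\label{comm}
\|[\p_t+L,\cD^s]u\|_X\lesssim\e\|u\|_{X^s}+\sum_{j=1}^s\lambda_{j+3}\|u\|_{X^{s-j+1/2}}.
\end{equation}
We use that multiplication by a $C^1$ function is bounded on $X$, and we write
\[
Lu=V\p_xu+(\p_xV)u+\big(i\tanh(D)w+\p_xK_1w,\ \p_x(a\eta)\big).
\]
For the transport part,
\[
[\p_t+V\p_x,\cD]=-e\cD,\qquad e=\varrho^{-1}\big(\p_t\varrho+\p_x(\varrho V)\big).
\]
The only term of order $s$ in $[\p_t+V\p_x,\cD^s]u$ is $-se\cD^su$. By \eqref{H2} it gives the first term in \eqref{comm}. The other terms, and $[\p_xV,\cD^s]u$ where $\p_xV$ is the derivative of $V$, are bounded by $\sum_{j=1}^s\lambda_{j+2}\|u\|_{X^{s-j}}$.

The off-diagonal terms gain half a derivative. Indeed, by Leibniz' rule and Lemma~\ref{lem:K}(i),
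\begin{align*}
\|\p_x(a\cD^s\eta)-\cD^s\p_x(a\eta)\|_{H^{-3/4}}&\lesssim\sum_{i=0}^s\lambda_{i+2}\|\eta\|_{H^{s-i-3/4}},\\
\|[\tanh(D),\cD^s]w\|_{H^{-1/4}}&\lesssim\|w\|_{H^{s-5/4}},\\
\|[\p_xK_1,\cD^s]w\|_{L^2}&\lesssim\lambda_3\|w\|_{H^{s-2}}+\lambda_{s+2}\|w\|_{H^{-1}}.
\end{align*}
This proves \eqref{comm}.

Let $\vartheta=(j-\frac12)/s$. Since $\lambda_4\lesssim1$, interpolation and Young's inequality give
\[
\lambda_{j+3}\|u\|_{X^{s-j+1/2}}\lesssim\|u\|_{X^s}^{1-\vartheta}(\lambda_{s+4}\|u\|_X)^\vartheta\lesssim\e\|u\|_{X^s}+\e^{1-2s}\lambda_{s+4}\|u\|_X.
\]
We apply Theorem~\ref{thm:energy} to $u$ and to $\cD^su$. Gronwall's lemma on $[0,T/\e]$ then yields
\begin{equation}\label{Xs}
\sup_t\|u\|_{X^s}\lesssim\int_0^{T/\e}\big(\|g\|_{X^s}+\e^{-2s}\lambda_{s+4}\|g\|_X\big)\,dt.
\end{equation}

\step2 Time derivatives. For $j+l<s$, the equation gives
\[
\p_t^{j+1}\p_x^lu=\p_t^j\p_x^lg-J\cH\p_t^j\p_x^{l+1}u-J[\p_t^j\p_x^{l+1},\cH]u.
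\]
By Lemma~\ref{lem:K}(i), the commutator is bounded in $L^2(\Sigma)$ by $C\sum_{i=1}^s\lambda_i|u|_{s-i}$. By interpolation, this is at most $c'|u|_s+C_{c'}\lambda_s|u|_0$ for any $c'>0$. Induction on $j$ yields
\[
|u|_s\lesssim\|u\|_{L^2_tH^s_x}+|g|_s+\lambda_s|u|_0.
\]
Since $X^{s+1}\subset H^s\times H^s$ and $\lambda_5\lesssim1$, we conclude by \eqref{Xs} at the orders $s+1$ and $1$. \qed

\section{Proof of the convergence result}\label{sec:proof}

\subsection{Structure of the proof}

Both theorems follow from a nonlinear stability result for the following class of flows.

\begin{defin}\label{def:adm}
A family $U_a\in H^\infty_+$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] $U_a$ is slow, $|U_a|_s\lesssim\e^{-1}$ for all $s$, and \eqref{geom} holds;
\item[(ii)] the associated functions $a,V,m$ are slow, and $\min(a,m,am-V^2)\ge c$;
\item[(iii)] the associated discharge satisfies $\|\p_xQ\|_{C^3}\lesssim\e$.
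\end{itemize}
\end{defin}

\begin{theor}\label{thm:stab}
There is an integer $M\ge5$, depending only on $p$, with the following property. Let $U_a$ be admissible, and let $f\in H^\infty_+$ satisfy $|f|_M\le\e^M$. For small $\delta$, the equation $\cP(U)=\cP(U_a)+f$ has a unique smooth solution on $\Sigma$, and
\[
\|U-U_a\|_{C^0}+\|\cZ[U]-\cZ[U_a]\|_{C^0}\le\e^2.
\]
\end{theor}

We first deduce the main results, and then prove Theorem~\ref{thm:stab}.

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\delta=\sqrt\mu/\gamma$, $p=1+1/\kappa$ and $\bb^+=\bb$. Let $U_a$ be given by Propositions~\ref{prop:SV} and~\ref{prop:app}, with $2N\ge p(M+2)$. Then $f=F_\e-\cP(U_a)$ satisfies $|f|_M\le\e^M$ for small $\gamma$.

The family $U_a$ is admissible. Item (i) holds because $U_a\in\cB$. Item (ii) follows from Proposition~\ref{prop:exp}, since $Z_0$ stays in a compact subset of $\mathcal O$, so that $h-v^2\ge c$. Item (iii) follows from the first component of $\cP(U_a)=F_\e-f$.

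Theorem~\ref{thm:stab} provides the solution $U$. The error estimate follows from Propositions~\ref{prop:SV} and~\ref{prop:app}, since $\e^2\le\delta^2=\mu/\gamma^2$. \qed

\subsection{Proof of Theorem~\ref{thm:rough}}

Set $\ell=\gamma/\sqrt\mu\le\e^{2\kappa}$ and $\delta=\e$. The bottom is $\bb=-1+b(\cdot/\ell)$, and we take $\bb^+=-1+b^*$.

\step1 Flattening the bottom. Write $\mathsf x=x+iz$. We apply the Riemann mapping theorem in the variable $e^{2\pi i\mathsf x/\ell}$. This gives a number $b_\ell$ and a conformal map $\Xi$ from $\{z>\bb\}$ onto $\{z>-1+b_\ell\}$, such that $\Xi(\mathsf x)-\mathsf x$ is $\ell$-periodic and tends to $0$ as $z\to\infty$.

Let $\mathsf x_0$ be a crest of the bottom. The function $\frac\ell\pi\operatorname{Re}\operatorname{arccosh}e^{-i\pi(\mathsf x-\mathsf x_0)/\ell}$ is positive and harmonic outside the vertical half-lines below $\mathsf x_0+\ell\mathbb Z$. It equals $z-\bb^++O(\ell)$ for $z\ge\bb^+$. By the maximum principle, $\operatorname{Im}\Xi+1-b_\ell$ lies between $z-\bb^+$ and this function. Hence $0\le b^*-b_\ell\lesssim\ell$, and $\operatorname{Im}\Xi-z=O(\ell)$ for $z\ge\bb^+$. By Fourier series, $\Xi(\mathsf x)-\mathsf x$ and all its derivatives are $O(e^{-c/\ell})$ for $z\ge\bb^++c$.

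\step2 Conclusion. By continuous dependence, the Saint-Venant system with constant bottom $b_\ell$ has a solution $Z_0=Z^*+O(\ell)$ up to time $T$, with uniformly bounded derivatives. Apply Proposition~\ref{prop:app} to this flat bottom, with $\gamma$ replaced by $1$ and $2N\ge M+2$. As above, we obtain a family $U_a=\cU(Z^*,b^*)+O(\ell+\e^2)$ that is admissible for the flat bottom, with residual $O(\e^{M+1})$.

The map $\Xi$ sends the domain between $\bb$ and $\zeta_a$ onto a domain with flat bottom, whose surface differs from $\zeta_a$ by $O(e^{-c/\ell})$ in every $C^k$. By Lemma~\ref{lem:m} and conformal invariance, the functions $m$ associated with the true bottom and with the flat one differ by $O(\e^j)$ in $C^k$, for all $j,k$. By Lemma~\ref{lem:K}(i), the same holds for $Q,E,V,a$ in every $H^s(\Sigma)$. So $U_a$ is admissible for the true bottom too, with residual $O(\e^{M+1})$, and Theorem~\ref{thm:stab} applies. \qed

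\subsection{Proof of Theorem~\ref{thm:stab}}

We start with the weight required in \eqref{H2}.

\begin{lem}\label{lem:rho}
If $U_a$ is admissible, then $\varrho=(1+(\p_x\zeta_a)^2)m$ satisfies \eqref{H2}.
\end{lem}

\begin{proof}
Since $\varrho$ and $V$ are slow, it suffices to show that $\p_x(\varrho V)$ and $\p_x^2(\varrho V)$ are $O(\e)$. Fix $t$ and $x_0$. Let $\Psi$ be the stream function, that is, the bounded harmonic function equal to $0$ on the bottom and to $Q$ on the surface. Set $\Psi'=\Psi-Q(x_0)\Theta$. By \eqref{defm}, on the surface we have
\[
\varrho V-Q(x_0)=\varrho\,\p_z\Psi'.
\]
By item (iii), the boundary values of $\Psi'$ are $O(\e|x-x_0|)$. Comparison with the harmonic function $C\e\cosh(\lambda(x-x_0))\cos(\lambda z)$, for a small fixed $\lambda$, gives $\Psi'=O(\e)$ for $|x-x_0|\le1$. By item (iii) and the local Schauder estimate, the derivatives of $\Psi'$ up to order three are $O(\e)$ near the point $(x_0,\zeta_a(x_0))$. The claim follows.
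\end{proof}

We now use a Nash--Moser iteration with losses of powers of $\e$, in the spirit of Texier and Zumbrun \cite{TZ}. Set $\cF(W)=\cP(U_a+W)-\cP(U_a)-f$.

\step1 Tame estimates. Let $W\in H^\infty_+$, with $|W|_{10}\le\e$. Consider the state $U_a+W$. By Lemmas~\ref{lem:K} and~\ref{lem:m} and Sobolev embedding, we have $m\simeq1$ and
\[
\|m\|_{C^s}\lesssim1+|W|_{s+5},\qquad|Q|_s\lesssim\e^{-1}(1+|W|_{s+5}).
\]
By \eqref{BVa} and Moser's product estimate, there are exponents $q_s$, depending only on $s$, such that
\[
|(E,Q,B,V,a-1)|_s\lesssim\e^{-q_s}(1+|W|_{s+10}).
\]
The same lemmas show that these five functions (in $H^s_+$), the function $m$ (in $C^s$) and the operator $K$ (on $H^s_+$) are Lipschitz in $W$ on the ball $\{|W|_{s+10}\le\e\}$, with constant $O(\e^{-q_s})$.

Let $\sigma=n(p)+20$ and $A=\e^{-q}$, where the integer $q$ is large and depends only on $p$. If $|W|_{2\sigma}\le A^{-1}$, then $(a,V,m)$ differs from its value at $U_a$ by at most $\e^n$ in $C^n$. Hence \eqref{H1} holds, and so does \eqref{H2} with the weight of Lemma~\ref{lem:rho}. By \eqref{lin} and Proposition~\ref{prop:tame}, $\cF'(W)$ is invertible on $H^\infty_+$. For $W$ and $W'$ in this ball, and $s\le25\sigma$, we obtain
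\begin{align}
|\cF(W)|_s&\le A(1+|W|_{s+\sigma}),\label{N1}\\
|\cF'(W)^{-1}g|_s&\le A(|g|_{s+\sigma}+|W|_{s+\sigma}|g|_\sigma),\label{N2}\\
|\cF'(W)Y|_\sigma&\le A|Y|_{2\sigma},\label{N3}\\
|\cF(W')-\cF(W)-\cF'(W)(W'-W)|_\sigma&\le A|W'-W|_{2\sigma}^2.\label{N4}
\end{align}
The last bound follows from the Lipschitz continuity of the coefficients in \eqref{lin}. We take $M=40\sigma q$, which in particular controls $f$ in \eqref{N1}. For $s>25\sigma$, \eqref{N1} and \eqref{N2} hold on the same ball, with some finite constants in place of $A$.

\step2 Iteration. Let $\varphi\in C_c^\infty((0,1)\times\R)$ be real, with integral $1$ and vanishing moments of orders $1$ to $24\sigma$. Let $\mathcal S_\theta$ be the convolution with $\theta^2\varphi(\theta\,\cdot)$. It only uses past values, so it acts on $H^s_+$. For $\theta\ge1$,
\[
|\mathcal S_\theta Y|_{s+2\sigma}\lesssim\theta^{2\sigma}|Y|_s,\qquad|(1-\mathcal S_\theta)Y|_{2\sigma}\lesssim\theta^{-22\sigma}|Y|_{24\sigma}.
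\]
Set $\theta_0=A^4$, $\theta_{i+1}=\theta_i^{3/2}$, $W_0=0$, and
\[
Y_i=\cF'(W_i)^{-1}\cF(W_i),\qquad W_{i+1}=W_i-\mathcal S_{\theta_i}Y_i.
\]
We prove by induction that
\[
|W_i|_{2\sigma}\le\sum_{j<i}\theta_j^{-7\sigma},\qquad1+|W_i|_{26\sigma}\le\theta_i^{6\sigma},\qquad|\cF(W_i)|_\sigma\le\theta_i^{-10\sigma}.
\]
The first bound keeps $W_i$ in the ball of Step~1. For $i=0$, the claim holds by the choice of $M$. If it holds at rank $i$, then \eqref{N1} and \eqref{N2} give $|Y_i|_0\le2A\theta_i^{-10\sigma}$ and $|Y_i|_{24\sigma}\le2A^2\theta_i^{6\sigma}$. Hence
\[
|W_{i+1}-W_i|_{2\sigma}\le CA\theta_i^{-8\sigma},\qquad1+|W_{i+1}|_{26\sigma}\le CA^2\theta_i^{8\sigma}.
\]
By \eqref{N3} and \eqref{N4},
\[
|\cF(W_{i+1})|_\sigma\le A|(1-\mathcal S_{\theta_i})Y_i|_{2\sigma}+A|W_{i+1}-W_i|_{2\sigma}^2\le CA^3\theta_i^{-16\sigma}.
\]
Since $CA^3\le\theta_i$ for small $\e$, the claim holds at rank $i+1$.

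Thus $W_i$ converges in $H^{2\sigma}_+$ to some $W$, with $|W|_{2\sigma}\le2A^{-28\sigma}$.

\step3 Regularity. Fix the parameters and $s\ge0$. By \eqref{N1} and \eqref{N2},
\[
1+|W_{i+1}|_{s+2\sigma}\le C_s\theta_i^{2\sigma}(1+|W_i|_{s+2\sigma}),
\]
where $C_s$ may now depend on $\e$ and $f$. Since $\prod_{j\le i}\theta_j\le\theta_i^3$, this gives $|W_{i+1}-W_i|_s\le C_s'\theta_i^{7\sigma}$ for every $s$. Interpolating with $|W_{i+1}-W_i|_0\le\theta_i^{-7\sigma}$, we see that $W_i$ converges in every $H^s_+$. So $W\in H^\infty_+$ and $\cF(W)=0$. The bound on $|W|_{2\sigma}$ and the Lipschitz estimates of Step~1 give the inequality stated in the theorem.

\step4 Uniqueness. Let $U_a+W'$ be another smooth solution, and set $Y=W'-W$. Assume that $Y$ vanishes up to a time $t_*<T/\e$. The estimates of Step~1 remain valid when $\Sigma$ is replaced by $(-\infty,t']\times\R$, with $t'\le T/\e$. On this domain $|Y|_{4\sigma}\to0$ as $t'\downarrow t_*$. In particular, $W'$ belongs to the ball of Step~1 for $t'$ close to $t_*$. By \eqref{N2}, \eqref{N4} and interpolation,
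\[
|Y|_0\le2A^2|Y|_{2\sigma}^2\le CA^2|Y|_0|Y|_{4\sigma}.
\]
Hence $Y$ vanishes beyond $t_*$, and by continuation $Y=0$ on $\Sigma$. \qed

\begin{thebibliography}{99}

\bibitem{ASL} B.~Alvarez-Samaniego and D.~Lannes. Large time existence for 3D water-waves and asymptotics. \emph{Invent. Math.} 171 (2008).

\bibitem{BM} D.~Bresch and G.~M\'etivier. Anelastic limits for Euler-type systems. \emph{Appl. Math. Res. Express} (2010).

\bibitem{BG} F.~P.~Bretherton and C.~J.~R.~Garrett. Wavetrains in inhomogeneous moving media. \emph{Proc. Roy. Soc. A} 302 (1968).

\bibitem{CG} A.~Corli and O.~Gu\`es. Stratified solutions for systems of conservation laws. \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{CGNS} W.~Craig, P.~Guyenne, D.~P.~Nicholls and C.~Sulem. Hamiltonian long-wave expansions for water waves over a rough bottom. \emph{Proc. Roy. Soc. A} 461 (2005).

\bibitem{CLS} W.~Craig, D.~Lannes and C.~Sulem. Water waves over a rough bottom in the shallow water regime. \emph{Ann. Inst. H. Poincar\'e C} 29 (2012).

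\bibitem{E} W.~E. Propagation of oscillations in the solutions of 1-D compressible fluid equations. \emph{Comm. Partial Differential Equations} 17 (1992).

\bibitem{FM} T.~Fradin and B.~Melinand. Large-time existence for the gravity water waves equations. arXiv:2611.32994.

\bibitem{GL} A.~Gloria and D.~Lee. Consistency analysis for combined homogenization and shallow water limit of water waves. arXiv:2605.05869.

\bibitem{Ig} T.~Iguchi. A shallow water approximation for water waves. \emph{J. Math. Kyoto Univ.} 49 (2009).

\bibitem{KLR} D.~I.~Ketcheson, L.~L\'oczi and G.~Russo. A multiscale model for weakly nonlinear shallow water waves over periodic bathymetry. arXiv:2311.02603.

\bibitem{La05} D.~Lannes. Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{La13} D.~Lannes. \emph{The water waves problem: mathematical analysis and asymptotics}. Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

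\bibitem{MG} B.~M\'esognon-Gireau. The Cauchy problem on large time for the water waves equations with large topography variations. \emph{Ann. Inst. H. Poincar\'e C} 34 (2017).

\bibitem{Pa} M.~O.~Paulsen. The shallow-water limit of linear water waves over a discontinuous bottom. arXiv:2609.10170.

\bibitem{RG} R.~Raj and A.~Guha. Explosive instability due to flow over a rippled bottom. \emph{Nonlin. Processes Geophys.} 26 (2019).

\bibitem{RP} R.~R.~Rosales and G.~C.~Papanicolaou. Gravity waves in a channel with a rough bottom. \emph{Stud. Appl. Math.} 68 (1983).

\bibitem{Ta} M.~E.~Taylor. Reflection of singularities of solutions to systems of differential equations. \emph{Comm. Pure Appl. Math.} 28 (1975).

\bibitem{TZ} B.~Texier and K.~Zumbrun. Nash--Moser iteration and singular perturbations. \emph{Ann. Inst. H. Poincar\'e C} 28 (2011).

\bibitem{Yih} C.-S.~Yih. Instability of surface and internal waves. \emph{Adv. Appl. Mech.} 16 (1976).

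\bibitem{Zw} M.~Zworski. \emph{Semiclassical analysis}. Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
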